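\documentclass{article}
\usepackage[a4paper,left=2cm,right=2cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\MM}{\mathcal M}
\newcommand{\CC}{\mathcal C}

\title{Transversality, arithmeticity and maximality of thin monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Zariski dense subgroup of $\Sp_{2g}\Z$, $g\geqslant2$, containing a transvection is thin if and only if its vanishing cycles are transverse in a quantitative sense. Transversality, the usual way of proving thinness, is therefore also necessary for it. This gives two tests for arithmeticity: one in terms of the eigenvalues of a single element, and one for hypergeometric groups that is uniform in the degree. As the main application, we show that the seven thin hypergeometric Calabi--Yau monodromy groups have finite index in every thin group containing them. The monodromy group of the mirror quintic is a maximal subgroup of a congruence subgroup of $\Sp_4\Z$.
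\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{From the Lyapunov equality to transversality}

A Zariski dense subgroup of an arithmetic group is \emph{thin} if its index is infinite, and \emph{arithmetic} otherwise. Sarnak \cite{Sar} asked which monodromy groups are thin and what the distinction means geometrically. The model case is the list of fourteen hypergeometric families of Calabi--Yau threefolds. Seven have thin monodromy by Brav--Thomas \cite{BT}, and seven have arithmetic monodromy by Singh--Venkataramana \cite{SV} and Singh \cite{Sin}.

Experiments of Kontsevich indicated that the thin cases are exactly those in which the sum of the positive Lyapunov exponents attains the lower bound later proved by Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ}. Filip \cite{Fil} established the equality in these cases and constructed a transverse limit curve for their monodromy. Yu and Zhang \cite{YZ}, following Daniel--Deroin \cite{DD}, showed that equality always keeps the limit set away from a family of hyperplanes. Outside Hermitian exceptions, they deduced that the monodromy is not a lattice.

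In these works, and in the ping-pong arguments of \cite{BT,BDNthin}, transversality is a sufficient condition for thinness. The available criteria for arithmeticity are of another kind. They ask for an exact algebraic configuration, such as commuting unipotent elements \cite{Ven,SV,BDN} or a lattice in a large subgroup \cite{CV}. For hypergeometric groups the configuration is often found by a computer search \cite{BDN}. These criteria leave open whether a group can fail to be transverse and still be thin.

We show that it cannot, in a quantitative sense, if the group contains a symplectic transvection. For a variation of Hodge structure of odd weight, a conifold point provides such an element.

\subsection{A transversality criterion for thinness}

Let $(V,\omega)$ be a real symplectic space of dimension at least four, and let $V_\Z$ be a lattice on which $\omega$ is rational. Let $\Gamma<\Sp(V_\Z)$ be Zariski dense and contain a transvection $T$. We normalize $\omega$ so that
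\[Tx=x+\omega(w,x)w,\qquad w\in V_\Z\text{ primitive}.\]
We call the elements of $\Delta=\Gamma w$ \emph{vanishing cycles}. Fix a Euclidean norm $\|\cdot\|$ on $V$, and write $|x|$ for the norm of $x$ in $V/\R w$.

\begin{theorem}[Theorem~\ref{thm:criterion}]\label{thm:A}
The group $\Gamma$ is thin if and only if there is a constant $C$ such that every vanishing cycle $u\neq\pm w$ satisfies $\omega(w,u)\neq0$ and
\begin{equation}\label{eq:main}
\frac{|u|}{|\omega(w,u)|}\leqslant\exp\left(C\sqrt{1+\log|\omega(w,u)|}\right).
\end{equation}
\end{theorem}

In particular, $\Gamma$ is arithmetic if vanishing cycles $u_n$ with $\|u_n\|\to\infty$ approach a point of $\PP(w^\perp)$ other than $[w]$ at a rate $\|u_n\|^{-c}$, however small $c>0$ may be. No finite generation is assumed.

Two questions remain open. We do not know whether the right side of \eqref{eq:main} can be replaced by a constant, which would say that the limit set meets $\PP(w^\perp)$ only at $[w]$. Nor do we prove that thinness implies the Lyapunov equality.

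\subsection{Two tests for arithmeticity}

The first test involves only one characteristic polynomial.

\begin{theorem}[Corollary~\ref{cor:eigen}]\label{thm:B}
Suppose that some element of $\Gamma$ has exactly two eigenvalues of largest modulus, counted with multiplicity, and that their ratio is not a root of unity. Then $\Gamma$ is arithmetic.
\end{theorem}

For the second, let $f,g\in\Z[x]$ be coprime products of cyclotomic polynomials, of the same degree at least four, with $f(0)=g(0)=1$. Assume that the hypergeometric group $\Gamma(f,g)$ generated by their companion matrices is Zariski dense in a symplectic group. Write
\[g/f=1+c_1x+c_2x^2+\cdots.\]
Singh and Venkataramana \cite{SV} proved that $\Gamma(f,g)$ is arithmetic when $0<|c_1|\leqslant2$. We obtain a criterion for every value of $c_1$.

\begin{theorem}[Corollary~\ref{cor:hyp}]\label{thm:C}
For every $a\geqslant1$ there is a constant $C(a)$, independent of the degree, such that $\Gamma(f,g)$ is arithmetic whenever $|c_1|\leqslant a$ and $|c_1^2-c_2^2+c_1c_3|\geqslant C(a)$.
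\end{theorem}

\subsection{Maximality of thin monodromy}

Filip's \emph{Assumption A} for a variation with Hodge numbers $(1,1,1,1)$ requires the middle component of the Higgs field to be an isomorphism, in the logarithmic sense at cusps and in the orbifold sense at points of finite monodromy. It implies the Lyapunov equality, and it holds for the seven thin families \cite[Theorems~1 and~6]{Fil}. Theorem~\ref{thm:A} determines the thin overgroups of such a monodromy group.

\begin{theorem}[Theorem~\ref{thm:max} \& Corollaries~\ref{cor:VHS}, \ref{cor:quintic}]\label{thm:D}
Let $\Gamma_0<\Sp(V_\Z)$ be the monodromy group of a polarized integral variation with Hodge numbers $(1,1,1,1)$ satisfying Assumption~A. Suppose that $\Gamma_0$ is Zariski dense and contains a transvection. Then there is a largest thin subgroup $\widehat\Gamma<\Sp(V_\Z)$ containing $\Gamma_0$. It contains $\Gamma_0$ with finite index, and it is a maximal subgroup of a congruence subgroup of $\Sp(V_\Z)$.

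For the mirror quintic, $\widehat\Gamma=\{\pm1\}\Gamma_0$, and $\Gamma_0\cong\Z*\Z/5$ is itself a maximal subgroup of a congruence subgroup.
\end{theorem}

Thus the quintic monodromy and any one integral symplectic matrix outside $\pm\Gamma_0$ generate a lattice. Maximal subgroups of infinite index in higher-rank lattices exist by Margulis--Soifer \cite{MS}. Their construction and that of Gelander--Meiri \cite{GM} use Zorn's lemma and give little information on the structure of the subgroup; see the survey \cite{GGS}. Here the maximal subgroup is generated by two explicit matrices. Our argument also shows that a Zariski dense integral Hitchin group and any integral transvection generate a lattice (Corollary~\ref{cor:hitchin}).

\subsection{Three affine shears}

All of these results rest on a statement about triples of integers. Fix an integer $q\geqslant10$. For $i\in\Z/3$, let $S_i$ be the linear map of $\R^3$ that adds $qy_i$ to $y_{i-1}$ and subtracts $qy_i$ from $y_{i+1}$. The free group $G=\langle S_1,S_2,S_3\rangle$ preserves $y_1+y_2+y_3$.

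\begin{theorem}[Theorem~\ref{thm:shears}]\label{thm:E}
There are $\epsilon>0$ and $N_0$, depending only on $q$, such that every $y\in\Z^3$ with $N=|y_1+y_2+y_3|\geqslant N_0$ and $|y_2|\leqslant N^\epsilon$ is fixed by a nontrivial element of $G$.
\end{theorem}

The proof shows that a free orbit would have more than $N^2$ points in the unit square of the plane $y_1+y_2+y_3=1$, all with denominator $N$. The first $N^{1+\eta/2}$ points, for some $\eta>0$, come from Beardon's observation \cite{Bea} that a parabolic element pushes the dimension of a Fuchsian limit set above $1/2$. A planar set of dimension greater than one has large projections at many scales. At each such scale, most of its points can be moved in many different ways without leaving a small neighbourhood of a vertex. This multiplies the number of points by a fixed power of $N$, and the argument can be repeated.

The projection estimate is Kaufman's proof \cite{Kau} of Marstrand's theorem. Using one direction at many scales is an idea of Peres--Shmerkin \cite{PS} and Hochman--Shmerkin \cite{HS}. The guiding principle, that two Cantor sets whose dimensions sum to more than one should intersect robustly, is that of Moreira--Yoccoz \cite{MY}. Their theorem concerns generic Cantor sets, while ours are rigid, and integrality takes the place of perturbation.

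\paragraph{Organization}
Section~\ref{sec:setup} collects elementary facts on vanishing cycles and on the group $G$. Theorem~\ref{thm:E} is proved in Section~\ref{sec:shears}, and Theorems~\ref{thm:A} and~\ref{thm:B} in Section~\ref{sec:trans}. Section~\ref{sec:appl} contains the applications to hypergeometric groups and variations of Hodge structure.

\section{Vanishing cycles and affine shears}\label{sec:setup}

\subsection{Vanishing cycles}

We keep the notation $\Gamma,T,w,\Delta$ and put $m(x)=\omega(w,x)$. For $u\in\Delta$, the transvection $T_ux=x+\omega(u,x)u$ belongs to $\Gamma$, and $\omega(u,V_\Z)\subset\Z$. The set $\Delta$ is Zariski dense in $V$. We use the following form of the criterion of Singh--Venkataramana.

\begin{lemma}[{\cite[Lemma~1]{BDN}}]\label{lem:BDN}
A Zariski dense subgroup of $\Sp(V_\Z)$ has finite index if and only if it contains two transvections whose directions are linearly independent and $\omega$-orthogonal.
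\end{lemma}

So if $\Gamma$ is thin, then $\omega(u,v)\neq0$ for all $u,v\in\Delta$ with $u\neq\pm v$.

\subsection{The group of three shears}

Put $R(y_1,y_2,y_3)=(y_2,y_3,y_1)$, $S=S_2$ and $\widetilde G=\langle R,S\rangle$. Then $S_1=RSR^{-1}$ and $S_3=R^{-1}SR$. On the plane $y_1+y_2+y_3=1$, with coordinates $(s,t)=(y_1,y_2)$,
\[R(s,t)=(t,1-s-t),\qquad S(s,t)=(s+qt,t),\qquad S_1(s,t)=(s,t-qs).\]
For $W\in\widetilde G$, let $\dot W$ be its linear part, which is its action on $y_1+y_2+y_3=0$. Let $\|W\|$ be the norm of $\dot W$. A \emph{letter} is an element $R^{\pm1}S^k$ with $k\neq0$. The letters generate a monoid $\MM$, whose elements we call \emph{words}. Put $e_1=(1,0)$, $e_2=(0,1)$ and $\CC=\{|s|\leqslant2|t|\}$.

\begin{lemma}\label{lem:pingpong}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The linear part of a letter $R^{\pm1}S^k$ preserves $\CC$. On $\CC$ it multiplies $|t|$ by a factor between $q|k|/2$ and $2q|k|$. For $W\in\MM$, the norm $\|W\|$ is comparable to $|t(\dot We_2)|$.
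\item We have $\widetilde G=\langle R\rangle*\langle S\rangle$, and only the powers of $S$ preserve the coordinate $y_2$.
\end{enumerate}
In particular, $G$ is free and has index three in $\widetilde G$, the monoid $\MM$ is free, and a word $W$ has $O(1+\log\|W\|)$ letters.
\end{lemma}

\begin{proof}
The linear parts of $RS^k$ and $R^{-1}S^k$ send $(s,t)$ to
\[(t,\,-s-t-kqt)\qquad\text{and}\qquad(-s-t-kqt,\,s+kqt).\]
This gives the first two assertions of (i). Hence the form $t\circ\dot W=as+bt$ has no zero on $\CC\setminus\{0\}$, so $|a|<|b|/2$. Both $\dot We_2$ and $\dot W(e_1+e_2)$ lie in $\CC$, and therefore have norm $O(|b|)$.

An element of the abstract free product outside $\langle S\rangle$ has the form $S^aWR^{\pm1}S^b$, where $W$ is a possibly empty product of letters. Now $\dot S$ fixes $e_1$, and $\dot R^{\pm1}e_1\in\CC\setminus\{0\}$. So the linear part of this element sends $e_1$ to a vector with $t\neq0$. This proves (ii).
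\end{proof}

The next lemma is the case of \cite{Bea} that we need.

\begin{lemma}\label{lem:fractions}
There is $\eta=\eta(q)\in(0,1)$ with the following property. For all large $A$ there is a set $\mathcal F(A)$ of at least $A^{1+\eta}$ reduced fractions $\alpha=c/d\in(0,1/q]$ with $d\leqslant A$. For each of them there is a word $H_\alpha\in\MM$ fixing $(0,0)$ such that $\|H_\alpha\|=O(d)$ and
\[t(H_\alpha(s,t))=dt-cs.\]
\end{lemma}

\begin{proof}
For positive integers $a_i,b_i$, put $H=S_1^{a_n}S^{-b_n}\cdots S_1^{a_1}S^{-b_1}$. This is a word, because $S_1^aS^{-b}=(RS^a)(R^{-1}S^{-b})$. By induction on $n$, its matrix has bottom row $(-c,d)$, where $c/d$ is the continued fraction $[0;qb_1,qa_1,\ldots,qb_n,qa_n]$. Its largest entry is $d$, and $d\leqslant\prod_i(2qa_i)(2qb_i)$. Distinct sequences give distinct fractions.

Since the harmonic series diverges, there are $a_0$ and $\eta'>0$ with $\sum_{a\leqslant a_0}(2qa)^{-1-\eta'}=1$. Draw the $a_i,b_i$ independently with these probabilities, and stop as soon as $\prod_i(2qa_i)(2qb_i)$ exceeds $A/(2qa_0)^2$. Each outcome has $d\leqslant A$ and probability $O(A^{-1-\eta'})$. Any positive $\eta<\min(1,\eta')$ therefore works.
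\end{proof}

\section{Rational points near a vertex}\label{sec:shears}

In this section $q$ is fixed, $N$ is large, $\eta$ is given by Lemma~\ref{lem:fractions}, and $\beta=\eta/20$. The constants in $O$, $\lesssim$ and $\asymp$ are independent of $N$. They may depend on $q$, on the fixed exponents, and on constants introduced earlier. Put
\[\Omega_D(\lambda)=\{(s,t):|s|\leqslant D\lambda,\ \lambda/D\leqslant t\leqslant D\lambda\}.\]
A set is \emph{at level $\lambda$} if it lies in $\Omega_D(\lambda)$ with $D=O(1)$. Each operation below may increase $D$. This is harmless, because the number of operations is bounded independently of $N$.

\subsection{Two lemmata on words}

Write $F_k=RS^k$, so that $F_k(s,t)=(t,\,1-s-t-kqt)$.

\begin{lemma}\label{lem:step}
If $0<|t|\leqslant\lambda$, there is $k\in\Z$ with $F_k(s,t)=(t,t')$ and $q\lambda\leqslant t'\leqslant2q\lambda$. If moreover $|s|\leqslant1/4$ and $\lambda\leqslant1/(12q)$, then $1/2\leqslant q|kt|\leqslant2$.
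\end{lemma}

\begin{proof}
The possible values of $t'$ form a progression of step $q|t|$, and $kqt=1-s-t-t'$.
\end{proof}

So a point at a small level $\lambda$ can be kept at that level by a letter with $|k|\asymp1/\lambda$. The next lemma says that most points can be kept there in many ways.

\begin{lemma}\label{lem:branch}
For every $D$ there is $D'$ such that the following holds for all large $L=1/\lambda$. Call a point \emph{fertile} if at least $L^\beta$ words of norm at most $L^4$ send it into $\Omega_{D'}(\lambda)$. If $I\subset\Omega_D(\lambda)$ is a segment with direction in $\CC$, then the points of $I$ that are not fertile have total length $O(L^{-\beta}(|I|+\lambda^2))$.
\end{lemma}

\begin{proof}
By cutting or prolonging $I$, we may assume $|I|=\lambda^2$. Put $A=L^{1/16}$ and $\theta=(1-s-t)/t$. Along $I$, the function $\theta$ is monotone, with speed $\asymp L^2$. It ranges over an interval $\Theta$ of length $\asymp1$, on which $\theta\asymp L$. Also $s/t=\sigma+O(\lambda)$ on $I$, for a constant $\sigma=O(1)$.

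Fix $\theta_0\in\Theta$, and let $\mathcal K$ be the set of integers $k$ with $A\leqslant\theta_0/q-k\leqslant2A$. For $k\in\mathcal K$ we have $k\asymp L$, and $\theta-kq\asymp A$ on $\Theta$. Since $F_k(s,t)=(t,t(\theta-kq))$, the point $(s_2,t_2)=F_{k'}F_k(s,t)$ satisfies
\begin{equation}\label{eq:slope}
s_2\asymp A\lambda,\qquad\frac{t_2}{s_2}=\phi_k(\theta)-k'q+O(\lambda),\qquad\text{where }\ \phi_k(\theta)=\frac{kq+\sigma}{\theta-kq}.
\end{equation}

The fractions of $\mathcal F(A)$ are $A^{-2}$-separated. Place a rescaled copy of a fixed smooth bump function on each interval $\alpha+[\frac13A^{-2},\frac23A^{-2}]$, $\alpha\in\mathcal F(A)$, and extend with period $q$. This gives a function $0\leqslant\psi\leqslant1$ with mean $\bar\psi\gtrsim A^{\eta-1}$. The absolute values of its Fourier coefficients have sum $O(\|\psi\|_\infty+\|\psi'\|_\infty)=O(A^2)$.

Suppose that $\psi(\phi_k(\theta))>0$. By \eqref{eq:slope}, there are $k'\asymp L/A$ and $\alpha=c/d\in\mathcal F(A)$ such that $t_2/s_2-\alpha$ is positive and $\asymp A^{-2}$. Then $(s_3,t_3)=H_\alpha(s_2,t_2)$ satisfies
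\[|s_3|\lesssim A^2\lambda,\qquad t_3=ds_2(t_2/s_2-\alpha)\asymp d\lambda/A\leqslant\lambda.\]
By Lemma~\ref{lem:step}, a letter $F_{k''}$ with $|k''|\lesssim LA$ sends this point to level $\lambda$. The word $F_{k''}H_\alpha F_{k'}F_k$ has norm $O(L^3A)$, and different $k$ give different words. It therefore suffices to prove that
\[Y(\theta)=\sum_{k\in\mathcal K}\psi(\phi_k(\theta))\]
is $\gtrsim A^\eta$ outside a subset of $\Theta$ of measure $O(A^{-\eta})$.

We claim that for distinct $k,l\in\mathcal K$ and integers $(p,p')\neq(0,0)$, the phase $\Phi=p\phi_k+p'\phi_l$ satisfies
\begin{equation}\label{eq:vdc}
\left|\int_\Theta e^{2\pi i\Phi/q}\,d\theta\right|\lesssim A^2L^{-1/2}.
\end{equation}
By symmetry assume $p'\neq0$. With $v=\theta-kq$ and $v'=\theta-lq$,
\[-v^2\Phi'=p(kq+\sigma)+p'(lq+\sigma)(v/v')^2.\]
The right side is monotone in $\theta$, with derivative $\gtrsim L/A^2$ in absolute value. Hence $|\Phi'|\geqslant L^{1/2}A^{-2}$ outside an interval of length $O(A^2L^{-1/2})$. Since $\Phi''$ changes sign at most once, integration by parts gives \eqref{eq:vdc}.

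Expanding $\psi$ in its Fourier series and using $L^{1/2}=A^8$, we obtain
\[\int_\Theta\psi\circ\phi_k\lesssim\bar\psi,\qquad\int_\Theta(\psi\circ\phi_k-\bar\psi)(\psi\circ\phi_l-\bar\psi)=O(A^{-2})\quad(k\neq l).\]
Thus $\int_\Theta(Y-|\mathcal K|\bar\psi)^2\lesssim A\bar\psi$. As $|\mathcal K|\bar\psi\asymp A\bar\psi\gtrsim A^\eta$, Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{One projection at many scales}

Fix $\zeta\in(0,\beta/4]$ with $1/\zeta\in\Z$. Given a small $\kappa>0$, choose an integer $r\asymp N^{\zeta\kappa/6}$ and put
\begin{equation}\label{eq:par}
L=r^{1/\zeta}\asymp N^{\kappa/6},\qquad\lambda=1/L,\qquad\ell=5/\zeta,\qquad K=r^\ell=L^5.
\end{equation}
A \emph{square of depth $j$} is a half-open square of the grid $r^{-j}\Z^2$. Let $Q_j(z)$ be the one containing $z$. For integers $K\leqslant k<2K$, put $\pi_k(z_1,z_2)=(k/K)z_1+z_2$.

\begin{lemma}\label{lem:proj}
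There is $\kappa_0=\kappa_0(q)>0$ such that the following holds for fixed $\kappa\leqslant\kappa_0$ and large $N$. Let $Z\subset[0,1)^2\cap N^{-1}\Z^2$ have at least $N^{1+\eta/2}$ points, and let $\mu$ be its uniform probability measure. Then there are an integer $k\in[K,2K)$, a subset $Z'\subset Z$ with $\mu(Z')\gtrsim1$, and depths $\ell\leqslant j_1<\cdots<j_J$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $j_{i+1}-j_i\geqslant\ell$, $r^{j_J+\ell}\leqslant rN$ and $K^J\geqslant N^{\eta/10}$;
\item if $Q$ is a square of depth $j_i$ and side $\delta$, and $E$ is an interval of length $\delta/K$, then
\[\mu(Z'\cap Q\cap\pi_k^{-1}E)\leqslant r^2K^{-1}\mu(Q).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n$ be least with $r^n\geqslant N$. Then $n=O(1)$, and $n/\ell$ is large when $\kappa_0$ is small. For $z\in Z$ put
\[g_z(j)=-\log_r\mu(Q_j(z))-j.\]
A square of depth $n$ contains at most one point of $Z$. Hence $g_z(0)=0$ and $g_z(n)\geqslant\eta n/4$. Each square has $r^2$ subsquares of the next depth. So outside a set of measure at most $n/r$, we have $g_z(j+1)\leqslant g_z(j)+2$ for all $j<n$.

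For such $z$, call $j$ a \emph{Pliss depth} if $g_z(i)\geqslant g_z(j)$ for $j\leqslant i\leqslant n$. If $0\leqslant\tau<\eta n/4$, the last $j\leqslant n$ with $g_z(j)\leqslant\tau$ is a Pliss depth and has $g_z(j)>\tau-2$. Thus there are at least $\eta n/8$ Pliss depths. Since $n=O(1)$, all points of some $Z_1\subset Z$ with $\mu(Z_1)\gtrsim1$ have the same Pliss depths. Among them we select $\ell$-separated depths in $[\ell,n-\ell]$, with
\[J\geqslant\frac{\eta n}{8\ell}-2\geqslant\frac{\eta n}{10\ell}.\]
This gives (i).

Let $Q$ have depth $j_i$ and side $\delta$. For $0\leqslant a\leqslant\ell$, a subsquare of depth $j_i+a$ meeting $Z_1$ has measure at most $r^{-a}\mu(Q)$. Hence a disc of radius $\tau\delta$, with $1/K\leqslant\tau\leqslant2$, meets $Z_1\cap Q$ in measure $O(r\tau\mu(Q))$. On the other hand, if $z,z'$ are at distance $\tau\delta$, the proportion of $k$ with $|\pi_k(z-z')|\leqslant\delta/K$ is $O(1/(K\tau))$. Sum over dyadic $\tau$. For each $z\in Z_1\cap Q$, the average over $k$ of
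\[\mu\{z'\in Z_1\cap Q:|\pi_k(z-z')|\leqslant\delta/K\}\]
is then $O(rK^{-1}\mu(Q)\log K)$. This quantity exceeds $r^2K^{-1}\mu(Q)$ only for a proportion $O(r^{-1}\log K)=o(1)$ of the $k$. So for some $k$, half of the points of $Z_1$ satisfy that bound at all $J$ depths. These points form $Z'$.
\end{proof}

\subsection{Growth of the orbit}

The point of the next proposition is that the exponent gained does not depend on $\kappa$.

\begin{proposition}\label{prop:growth}
Fix $\kappa\leqslant\kappa_0$. Let $X\subset N^{-1}\Z^2$ be at level $N^{-\kappa}$, with $|X|\geqslant N^{1+\eta/2}$. For large $N$, there are at least $N^{\beta\eta/60}|X|$ pairs $(x,W)\in X\times\MM$ such that $\|W\|\leqslant N^{O(1)}$ and $Wx$ is at level $N^{-\kappa/6}$.
\end{proposition}

\begin{proof}
We use the parameters \eqref{eq:par}, so that $X$ is at level $\lambda/K$. Choose a positive integer $b=O(1)$ such that $s+bqt$ is positive and $\asymp\lambda/K$ on $X$. Identify $X$ with its image $Z$ under
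\[(s,t)\longmapsto z=(qK(s+bqt),\,t),\]
and apply Lemma~\ref{lem:proj}. The word $S_1^{-k}S^b=(RS^{-k})(R^{-1}S^b)$ sends the point corresponding to $z$ to
\[z^*=\left(\frac{z_1}{qK},\ \pi_k(z)\right),\]
which is at level $\lambda$. For a square $Q$ of side $\delta$, put $Q^*=\{z^*:z\in Z'\cap Q\}$. On $Q^*$, the coordinate $t$ varies by $O(\delta)$ and $s$ by $O(\delta/K)$.

Say that a word $W$ is \emph{adapted} to $Q$ if $WQ^*$ is at level $\lambda$ and $\|W\|\delta\lesssim\lambda^{1+\zeta}$. Given the second condition, it suffices to check the first at one point of $Q^*$. A word adapted to $Q$ is adapted to its subsquares. The empty word is adapted to all squares of depth at least $\ell$.

Let $W$ be adapted to a square $Q$ of depth $j_i$ and side $\delta$ that meets $Z'$. We extend $W$ in two stages.

\emph{Magnification.} Fix $p\in Q^*$. As long as $\|W\|\delta\leqslant\lambda^{2+\zeta}$, replace $W$ by $F_lW$, where Lemma~\ref{lem:step} supplies a letter $F_l$ keeping $Wp$ at level $\lambda$. By Lemma~\ref{lem:pingpong}, this multiplies $\|W\|$ by a factor $\asymp L$. After $O(1)$ steps, $W$ is still adapted and
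\begin{equation}\label{eq:mag}
\lambda^{2+\zeta}<\|W\|\delta\lesssim\lambda^{1+\zeta}.
\end{equation}

\emph{Branching.} Consider the segment $I=\{Wp+\tau\dot We_2:|\tau|\leqslant2\delta\}$. It is at level $\lambda$, has direction in $\CC$, and has length $\asymp\|W\|\delta$. For $z\in Z'\cap Q$, put $\tau(z)=\pi_k(z)-t(p)$. Then $|\tau(z)|\leqslant3\delta$, and we prolong $I$ to this range of parameters. Moreover,
\[Wz^*=Wp+\tau(z)\dot We_2+O(\|W\|\delta/K),\qquad\|W\|\delta/K\lesssim\lambda^6.\]
Cut the range of $\tau$ into intervals of length $\delta/K$. Call one of them \emph{bad} if the corresponding piece of $I$ has no fertile point. By Lemma~\ref{lem:branch} and \eqref{eq:mag}, there are $O(KL^{\zeta-\beta})$ bad intervals.

Discard each subsquare $Q'\subset Q$ of depth $j_i+\ell$ that contains some $z\in Z'$ with $\tau(z)$ in a bad interval. On $Q'$, the function $\tau$ varies by $O(\delta/K)$. So by Lemma~\ref{lem:proj}(ii), the discarded part of $Z'\cap Q$ has measure
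\begin{equation}\label{eq:loss}
O(KL^{\zeta-\beta}\cdot r^2K^{-1}\mu(Q))=O(L^{-\zeta}\mu(Q)).
\end{equation}
If $Q'$ meets $Z'$ and is not discarded, then $WQ'^*$ lies within $O(\lambda^6)$ of a fertile point. Choose $B=\lceil L^\beta\rceil$ words $W'$ of norm at most $L^4$ that send this point to level $\lambda$. They move $WQ'^*$ to within $O(\lambda^2)$ of its image, and $\|W'W\|\delta/K\lesssim\lambda^{2+\zeta}$. Hence each $W'W$ is adapted to $Q'$.

Start with the empty word on every square of depth $j_1$, and carry out both stages at the depths $j_1,\ldots,j_J$ in turn, for every word obtained so far. A \emph{history} is the list of extensions made. Before the $i$-th round, each square carries at most $B^{i-1}$ histories. Let $\Sigma_i$ be the $\mu$-integral over $Z'$ of the number of histories carried by a point after the $i$-th round. Then $\Sigma_0=\mu(Z')$, and \eqref{eq:loss} gives
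\[\Sigma_i\geqslant B\left(\Sigma_{i-1}-O(L^{-\zeta}B^{i-1})\right).\]
Since $J=O(1)$, we get $\Sigma_J\gtrsim B^J\geqslant N^{\beta\eta/50}$.

The resulting words have norm $N^{O(1)}$, so they have $O(\log N)$ letters. A history cuts its word into $O(1)$ pieces, so each word comes from at most $(\log N)^{O(1)}$ histories. Composing these words with $S_1^{-k}S^b$ gives the required pairs.
\end{proof}

\begin{theorem}\label{thm:shears}
There are $\epsilon>0$ and $N_0$, depending only on $q$, such that every $y\in\Z^3$ with $N=|y_1+y_2+y_3|\geqslant N_0$ and $|y_2|\leqslant N^\epsilon$ has nontrivial stabilizer in $G$.
\end{theorem}

\begin{proof}
Choose $0<\epsilon\leqslant\kappa_0$ with $(1+\eta)(1-2\epsilon)>1+\eta/2$. Suppose that the stabilizer is trivial. The $\widetilde G$-orbit of $y/(y_1+y_2+y_3)$ lies in $N^{-1}\Z^2$, and its point stabilizers have order at most three. In particular $t\neq0$ on the orbit, since $S$ fixes the line $t=0$. By Lemma~\ref{lem:step}, the orbit contains a point $x_0$ at level $N^{\epsilon-1}$.

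For $\alpha\in\mathcal F(N^{1-2\epsilon})$, the coordinates of $H_\alpha x_0$ are $O(N^{-\epsilon})$. One more letter sends this point to level $N^{-\epsilon}$. These words are distinct, and at most three words send $x_0$ to a given point. We obtain a set $X$ at level $N^{-\epsilon}$ with $|X|\geqslant N^{1+\eta/2}$. Each $x\in X$ is $W_xx_0$ for a word $W_x$ of norm $N^{O(1)}$.

Apply Proposition~\ref{prop:growth}. Since $\MM$ is free, the map $(x,W)\mapsto WW_x$ is $O(\log N)$-to-one on the pairs it provides. So the points $Wx$ form a set of the same kind as $X$, at level $N^{-\epsilon/6}$, with at least $N^{\beta\eta/70}|X|$ elements. Repeat with $\kappa=\epsilon/6,\epsilon/36,\ldots$. After $\lceil70/(\beta\eta)\rceil$ rounds, we have more than $N^2$ points of $N^{-1}\Z^2$ in $[-\frac14,\frac14]^2$. This is impossible for large $N$.
\end{proof}

\section{Transversality and arithmeticity}\label{sec:trans}

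\subsection{Triangles of vanishing cycles}

Let $v_1,v_2,v_3\in\Delta$ have nonzero pairings $a_{ij}=\omega(v_i,v_j)$ for $i\neq j$. We call such a triple a \emph{triangle}. The vector
\[\nu=a_{23}v_1+a_{31}v_2+a_{12}v_3\]
is orthogonal to $U=\operatorname{span}(v_1,v_2,v_3)$. Define $y\colon V\to\R^3$ by
\[y(x)=\bigl(a_{23}\,\omega(v_1,x),\ a_{31}\,\omega(v_2,x),\ a_{12}\,\omega(v_3,x)\bigr).\]
The sum of these coordinates is $\omega(\nu,x)$, which is the Pfaffian of the Gram matrix of $(v_1,v_2,v_3,x)$.

The transvection $T_{v_2}$ adds $(a_{12}a_{23}/a_{31})y_2$ to $y_1$ and subtracts the same amount from $y_3$. Put $q=10|a_{12}a_{23}a_{31}|$. Then a power of $T_{v_2}$ acts on $y$ as $S_2$, and similarly for the other indices. So every element of $G$ is induced by an element of $\Gamma$ preserving $U$. Let $\epsilon,N_0$ be the constants of Theorem~\ref{thm:shears} for this $q$.

\begin{proposition}\label{prop:triangle}
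Let $u\in\Delta$ and $P=|\omega(\nu,u)|$. If $P\geqslant N_0$ and $|a_{31}\,\omega(v_2,u)|\leqslant P^\epsilon$, then $\Gamma$ is arithmetic.
\end{proposition}

\begin{proof}
Since $P\neq0$, the vectors $v_1,v_2,v_3,u$ are independent. In particular $y$ is surjective. Put $a=\omega(v_2,u)$. By Lemma~\ref{lem:BDN}, we may assume $a\neq0$.

Theorem~\ref{thm:shears} gives a nontrivial $g\in G$ fixing $y(u)$. Let $\gamma\in\Gamma$ induce it and preserve $U$. Passing to a power, we may assume $\gamma\equiv1\pmod{a^2}$ on $V_\Z$; the power of $g$ is still nontrivial, because $G$ is free. The vanishing cycle $v=\gamma v_2\in U$ satisfies
\[\omega(v,u)=\omega(v_2,\gamma^{-1}u)=a,\qquad\omega(v_2,v)=ka^2\quad\text{for some }k\in\Z.\]
Therefore $v'=T_u^kv=v-kau$ is a vanishing cycle orthogonal to $v_2$.

Suppose that $v'$ is proportional to $v_2$. Then $k=0$, since $u\notin U$, and then $v=v_2$, since $\omega(v,u)=a$. Hence $g$ preserves $y_2$, and is a power of $S$ by Lemma~\ref{lem:pingpong}. But no nontrivial power of $S$ fixes $y(u)$, as $a\neq0$. So $v'$ and $v_2$ are independent, and Lemma~\ref{lem:BDN} applies.
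\end{proof}

\begin{corollary}\label{cor:pf}
For every $a\geqslant1$ there is $C(a)>0$, independent of $V$ and $\Gamma$, with the following property. Suppose that $u_0,u_1,u_2,u_3\in\Delta$ satisfy $|\omega(u_i,u_{i+1})|\leqslant a$ for $i=0,1,2$. If the Pfaffian of their Gram matrix has absolute value at least $C(a)$, then $\Gamma$ is arithmetic.
\end{corollary}

\begin{proof}
The four vectors are independent, so we may assume that their pairings are nonzero. Replace $u_0$ by some $T_{u_1}^ku_0$ with $0<|\omega(u_0,u_2)|\leqslant a^2$. This changes neither $\omega(u_0,u_1)$ nor the Pfaffian. Apply Proposition~\ref{prop:triangle} to the triangle $(u_1,u_2,u_0)$ and to $u=u_3$. Only finitely many values of $q$ can occur.
\end{proof}

\subsection{Proof of the criterion}

\begin{theorem}\label{thm:criterion}
The group $\Gamma$ is thin if and only if there is $C$ such that every $u\in\Delta\setminus\{\pm w\}$ satisfies $m(u)\neq0$ and \eqref{eq:main}.
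\end{theorem}

\begin{proof}
Suppose that $\Gamma$ has finite index. Choose integral vectors $b\in w^\perp\setminus\R w$ and $a\in b^\perp\setminus w^\perp$. For some $k\neq0$, the symplectic map $x\mapsto x+k\omega(a,x)b+k\omega(b,x)a$ belongs to $\Gamma$. It sends $w$ into $w^\perp\setminus\R w$, so the condition fails.

Suppose now that $\Gamma$ is thin. Then $m(u)\neq0$ for $u\neq\pm w$. Complete $w$ to a basis $w,w_1,w_2,\ldots$ of $V$ contained in $\Delta$. The triples $(w_1,w,w_j)$, $j\geqslant2$, are triangles. Modulo $w$, their vectors $\nu$ are $m(w_j)w_1-m(w_1)w_j$, and these span $w^\perp/\R w$. Hence the forms $\omega(\nu,\cdot)$ together with $m$ span the dual of $V/\R w$.

Let $u\in\Delta$ be such that $L=|u|/|m(u)|$ is large. Implied constants below are independent of $u$. For one of our finitely many triangles $(v_1,v_2,v_3)$, with $v_2=w$, we have $P=|\omega(\nu,u)|\asymp|u|$. The point $x_0=y(u)/\omega(\nu,u)$ then has second coordinate $|t_0|\asymp1/L$.

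By Lemma~\ref{lem:step}, there are points $x_{i+1}=F_{k_{i+1}}x_i$ with $q|t_i|\leqslant t_{i+1}\leqslant2q|t_i|$. Take $n=\lfloor c\log L\rfloor$, where $c>0$ is so small that $|t_i|\leqslant L^{-1/2}$ for $i\leqslant n$. The same lemma gives $q|k_i|/2\geqslant L^{1/3}$ for $2\leqslant i\leqslant n$. Put $W=F_{k_n}\cdots F_{k_1}$. Since $\dot F_{k_1}e_1=-e_2$, Lemma~\ref{lem:pingpong} yields
\[|t(\dot We_1)|\geqslant L^{(n-1)/3}.\]

Write $W=R^jg$ with $g\in G$. We see that $y_2(Wy(\cdot))=a\,\omega(v,\cdot)$ for some $v\in\Delta\cap U$ and $a\in\{a_{12},a_{23},a_{31}\}$. Evaluating at $u$ and at $w$, where $y(w)=a_{12}a_{23}(1,0,-1)$, gives
\[0<|\omega(u,v)|\lesssim P,\qquad|m(v)|\gtrsim L^{(n-1)/3}.\]
Choose $k$ so that the vanishing cycle $u'=T_u^kv=v+k\omega(u,v)u$ satisfies
\[|m(u')|\leqslant|\omega(u,v)m(u)|\lesssim P^2.\]
Since $\omega(\nu,v)=0$ and $P\geqslant|m(u)|$, we have
\[|\omega(\nu,u')|=|k\omega(u,v)|P\geqslant|k\omega(u,v)m(u)|\geqslant|m(v)|-O(P^2).\]
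As $\Gamma$ is thin, Proposition~\ref{prop:triangle} applied to $u'$ forces $|\omega(\nu,u')|\leqslant P^{O(1)}$. Therefore $L^{(n-1)/3}\leqslant P^{O(1)}$, that is,
\[(\log L)^2\lesssim\log P\lesssim\log|m(u)|+\log L.\]
This proves \eqref{eq:main}.
\end{proof}

\subsection{Dominant eigenvalues}

For $\gamma\in\Gamma$, put $m_\gamma=m(\gamma w)$.

\begin{proposition}\label{prop:bounded}
If $\Gamma$ is thin, there is $C$ such that
\[|m_\gamma\,\gamma x-m(\gamma x)\,\gamma w|\leqslant Cm_\gamma^2\,|x|\qquad\text{for all }\gamma\in\Gamma,\ x\in w^\perp.\]
\end{proposition}

\begin{proof}
If $\gamma w=\pm w$, both sides vanish. Otherwise $m_\gamma\neq0$, and
\[D_\gamma x=\gamma x-\frac{m(\gamma x)}{m_\gamma}\gamma w\]
defines a linear map from $V/\R w$ to $E=w^\perp/\R w$. Its restriction $h_\gamma$ to $E$ is invertible. Suppose, for a contradiction, that $\|h_\gamma\|/|m_\gamma|$ is unbounded.

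For $m(x)\neq0$, put $p(x)=x/m(x)\in V/\R w$. There is a unique $k$ for which $x'=\gamma T^kx$ satisfies $m(x')=\theta m_\gamma m(x)$ with $0<\theta\leqslant1$. We call $x\mapsto x'$ the \emph{move} by $\gamma$. It satisfies
\begin{equation}\label{eq:move}
p(x')=\frac{D_\gamma p(x)}{\theta m_\gamma}+p(\gamma w).
\end{equation}
If $p$ were bounded on $\Delta\setminus\{\pm w\}$, then \eqref{eq:move}, applied to a basis of vanishing cycles, would bound $\|D_\gamma\|/|m_\gamma|$. So $p$ is unbounded there.

The formula for $h_f$ makes sense for every $f\in\Sp(V)$ with $m_f\neq0$, and $m_fh_f$ is polynomial in $f$. Multiplying $f$ on the right by the stabilizer of $w$ multiplies $h_f$ by an arbitrary element of $\Sp(E)$. By Zariski density, there is thus a finite set $\mathcal E\subset\Gamma$ such that the $h_f$, $f\in\mathcal E$, span $\operatorname{End}(E)$. By compactness,
\[\max_{f\in\mathcal E}|hh_fe|\geqslant c\,\|h\|\,|e|\qquad(h\in\operatorname{End}(E),\ e\in E)\]
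for some $c>0$. Fix $\gamma$ with $c\|h_\gamma\|\geqslant3|m_\gamma m_f|$ for all $f\in\mathcal E$.

Write $p(x)=e+O(1)$ with $e\in E$, and choose the maximizing $f$ for $h=h_\gamma$. The move by $f$ followed by the move by $\gamma$ gives a vector $x''$ with $|m(x'')|\lesssim|m(x)|$ and, by \eqref{eq:move},
\[p(x'')=\frac{h_\gamma h_fe+O(1)}{\theta\theta'm_fm_\gamma},\qquad0<\theta,\theta'\leqslant1.\]
Hence $|p(x'')|\geqslant2|p(x)|$ whenever $|p(x)|$ is large. Iteration produces $u_n\in\Delta$ with $|p(u_n)|\geqslant2^n$ and $\log|m(u_n)|=O(n)$. This contradicts \eqref{eq:main}.
\end{proof}

\begin{corollary}\label{cor:eigen}
Suppose that $\gamma\in\Gamma$ has exactly two eigenvalues of largest modulus, counted with multiplicity, and that their ratio is not a root of unity. Then $\Gamma$ is arithmetic.
\end{corollary}

\begin{proof}
The two eigenvalues are complex conjugate. Let $\varrho$ be their modulus, $E_+$ the corresponding real plane, and $\pi$ the spectral projection onto $E_+$. The limit points of $\varrho^{-n}\gamma^n$ are the maps $O\pi$, where $O$ runs through a circle group acting transitively on $\PP(E_+)$.

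Replacing $w$ by another vanishing cycle, we may assume that it lies outside $E_+$, $E_+^\perp$, $\ker\pi$ and $(\ker\pi)^\perp$. Then $\pi w\neq0$, the form $m$ is nonzero on $E_+$, and $\pi(w^\perp)=E_+$. Choose $O$ with $m(O\pi w)=0$, and then $x\in w^\perp$ with $m(O\pi x)\neq0$.

Apply Proposition~\ref{prop:bounded} to $\gamma^n$ and divide by $\varrho^{2n}$, along a sequence with $\varrho^{-n}\gamma^n\to O\pi$. The left side tends to $|m(O\pi x)|\,|O\pi w|>0$ and the right side to zero. So $\Gamma$ is not thin.
\end{proof}

\section{Hypergeometric groups and variations of Hodge structure}\label{sec:appl}

\subsection{Hypergeometric groups}

Let $f,g$ be as in the introduction, with companion matrices $A,B$. Then $T=A^{-1}B$ is a transvection. Since $f$ and $g$ are self-reciprocal,
\begin{equation}\label{eq:series}
\frac{g(x)}{f(x)}=\frac{\det(1-xAT)}{\det(1-xA)}=1-\sum_{k\geqslant1}\omega(w,A^kw)x^k.
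\end{equation}

\begin{corollary}\label{cor:hyp}
If $|c_1|\leqslant a$ and $|c_1^2-c_2^2+c_1c_3|\geqslant C(a)$, then $\Gamma(f,g)$ is arithmetic.
\end{corollary}

\begin{proof}
By \eqref{eq:series}, the vanishing cycles $u_i=A^iw$ satisfy $\omega(u_i,u_j)=-c_{j-i}$ for $i<j$. The Pfaffian for $u_0,\ldots,u_3$ is $c_1^2-c_2^2+c_1c_3$. Apply Corollary~\ref{cor:pf}.
\end{proof}

\begin{example}
Take $f=(x-1)^2(x^2+1)^{2k}$ and $g=(x+1)^2(x^4+1)^k$. This is a primitive pair, so the group is Zariski dense in the symplectic group by \cite[Theorem~6.5]{BH}. Here $c_1=4$, $c_2=8-2k$ and $c_3=12-8k$, so the Pfaffian is $-4k^2$. The group is therefore arithmetic for all large $k$.
\end{example}

\subsection{Limit curves}

Let $\Pi<\mathrm{PSL}_2\R$ be a torsion-free lattice, and fix $o\in\mathbb H$. Write $\sigma_1\geqslant\sigma_2\geqslant\cdots$ for singular values. Following Filip, we call $\rho\colon\Pi\to\Sp(V_\Z)$ \emph{log-Anosov} if it has the following two properties. First, there are $c,C>0$ with
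\begin{equation}\label{eq:gap}
\sigma_1(\rho(\gamma))\leqslant Ce^{Cd(o,\gamma o)},\qquad\frac{\sigma_1(\rho(\gamma))}{\sigma_2(\rho(\gamma))}\geqslant ce^{cd(o,\gamma o)}\qquad(\gamma\in\Pi).
\end{equation}
Second, there is a continuous equivariant map $\xi\colon\partial\mathbb H\to\PP(V)$ such that $\xi(t)$ and $\xi(t')$ are not orthogonal for $t\neq t'$.

Such a $\rho$ is faithful, and we identify $\Pi$ with its image. Parabolic elements have polynomial growth by \eqref{eq:gap}, so they are quasi-unipotent by Kronecker's theorem. We assume that $\Pi$ is Zariski dense, and we call $\Lambda=\xi(\partial\mathbb H)$ the \emph{limit curve}.

\begin{lemma}\label{lem:approx}
Let $t\in\partial\mathbb H$ and $0\neq v\in V$. There are $v_n\in\Pi v$ and $c'>0$ such that $\|v_n\|\to\infty$ and $d([v_n],\xi(t))=O(\|v_n\|^{-c'})$. If $\xi(t)$ is rational, then $t$ is a parabolic fixed point.
\end{lemma}

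\begin{proof}
Suppose that $\gamma_no\to t$ and $\gamma_n^{-1}o\to t^-$. By \eqref{eq:gap}, each limit point of $\gamma_n/\|\gamma_n\|$ has rank one. Since $\Lambda$ spans $V$, some $\xi(t')$ with $t'\neq t^-$ lies outside its kernel. As $\gamma_nt'\to t$, its image is $\xi(t)$. The same argument for the symplectic adjoints $\gamma_n^{-1}$ shows that its kernel is $\xi(t^-)^\perp$.

Consequently, on a compact set of unit vectors disjoint from $\xi(t^-)^\perp$, we have $\|\gamma_nx\|\asymp\sigma_1(\gamma_n)$. The image of this set in $\PP(V)$ has diameter $O(\sigma_2/\sigma_1)$, which is $O(\sigma_1^{-c'})$ by \eqref{eq:gap}. Replacing $v$ by a translate, we may assume $v\notin\xi(t^-)^\perp$.

If $t$ is not parabolic, it is conical. We may then choose $\gamma_n$ so that $\gamma_n^{-1}t$ converges to a point other than $t^-$. By transversality, $\gamma_n^{-1}\xi(t)$ stays away from $\xi(t^-)^\perp$, so $v_n=\gamma_nv$ has the required properties. Also $\gamma_n^{-1}x\to0$ for $x\in\xi(t)$, so $\xi(t)$ contains no nonzero integral vector.

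If $t$ is parabolic, take $\gamma_n=\gamma^n$, where $\gamma\neq1$ is unipotent and fixes $t$. Then $\gamma^nv$ is a nonconstant polynomial in $n$. Its direction tends to $\xi(t)$ at the rate $O(1/n)$.
\end{proof}

\begin{proposition}\label{prop:cross}
Let $\Gamma\supset\Pi$ be a thin subgroup of $\Sp(V_\Z)$ containing a transvection with direction $u$. If $\xi(t)\subset u^\perp$, then $\xi(t)=[u]$ and $t$ is parabolic.
\end{proposition}

\begin{proof}
Suppose that $\xi(t)\neq[u]$, and apply Lemma~\ref{lem:approx} with $v=u$. Then $|\omega(u,v_n)|\lesssim\|v_n\|^{1-c'}$, while the norm of $v_n$ modulo $u$ is $\asymp\|v_n\|$. This contradicts Theorem~\ref{thm:criterion} for the transvection with direction $u$. So $\xi(t)=[u]$ is rational.
\end{proof}

\begin{corollary}\label{cor:hitchin}
Let $\Pi<\Sp(V_\Z)$ be the Zariski dense image of a Hitchin representation of a closed surface group. Then $\langle\Pi,T\rangle$ is arithmetic for every transvection $T\in\Sp(V_\Z)$.
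\end{corollary}

\begin{proof}
Hitchin representations are Anosov \cite{Lab}, and hence satisfy \eqref{eq:gap} \cite{BPS}. The limit curve deforms to the rational normal curve, which has odd degree $\dim V-1$. So it is not null-homotopic and meets every hyperplane. There are no parabolic points, and Proposition~\ref{prop:cross} applies.
\end{proof}

\subsection{Maximality}

For a Zariski dense $\Gamma<\Sp(V_\Z)$, let $\overline\Gamma$ be the intersection of the finite-index subgroups containing it. Each of these is a congruence subgroup \cite{BMS}, and $\Gamma$ has open closure in the congruence topology by strong approximation \cite{MVW,Nori}. Hence $\overline\Gamma$ is itself a congruence subgroup, of finite index.

\begin{theorem}\label{thm:max}
Let $\Pi<\Sp(V_\Z)$ be a Zariski dense log-Anosov group containing a transvection. Let $\widehat\Gamma$ be the stabilizer of its limit curve in $\Sp(V_\Z)$. Then:
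\begin{enumerate}[label=\textup{(\roman*)}]
\item $\widehat\Gamma$ is thin and contains every thin group that contains $\Pi$;
\item $[\widehat\Gamma:\Pi]<\infty$;
\item $\widehat\Gamma$ is a maximal subgroup of the congruence subgroup $\overline{\widehat\Gamma}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $T\in\Pi$ be a transvection with direction $w$. By \eqref{eq:gap} it is parabolic. Its fixed point $t_0$ has $\xi(t_0)=[w]$, and $\Lambda\cap\PP(w^\perp)=\{[w]\}$. Thus $\widehat\Gamma w$ does not meet $w^\perp\setminus\R w$. By the first paragraph of the proof of Theorem~\ref{thm:criterion}, $\widehat\Gamma$ is thin.

We claim that $\Lambda$ meets every hyperplane. Otherwise $\xi$ has a continuous lift $\tilde\xi\colon\partial\mathbb H\to V\setminus\{0\}$ with $\tilde\xi(t_0)=w$. Then $m\circ\tilde\xi$ has constant sign on $\partial\mathbb H\setminus\{t_0\}$. Fix $t\neq t_0$ and put $v=\tilde\xi(t)$. For large $|k|$, the vector $\tilde\xi(T^kt)$ is a positive multiple of $w+v/(k\,m(v))$, so $m$ takes on it the sign of $k$. This contradiction proves the claim.

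Let $\Gamma\supset\Pi$ be thin. For each $u\in\Gamma w$, the claim and Proposition~\ref{prop:cross} give $[u]\in\Lambda$. Since $\Pi[w]$ is dense in $\Lambda$, the curve $\Lambda$ is the closure of $\Gamma[w]$. So it is $\Gamma$-invariant, which proves (i).

By Lemma~\ref{lem:approx}, $\widehat\Gamma[w]$ consists of images of parabolic points, and so is a finite union of $\Pi$-orbits. For (ii), it remains to show that $\langle T\rangle$ has finite index in the stabilizer of $w$ in $\widehat\Gamma$. The group $\langle T\rangle$ acts cocompactly on $\Lambda\setminus\{[w]\}$. Hence for each $a\neq0$, the integral vectors $v$ with $[v]\in\Lambda$ and $m(v)=a$ form finitely many $\langle T\rangle$-orbits.

Choose a basis $(v_i)$ of $V$ in $\Pi w\setminus\{\pm w\}$. If $\gamma\in\widehat\Gamma$ fixes $w$, then $\gamma v_i=T^{k_i}v_i'$, with $v_i'$ in a fixed finite set. The identity
\[\omega(v_1,v_i)=\omega(v_1',v_i')-(k_i-k_1)\,m(v_1)m(v_i)\]
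determines $k_i-k_1$ from $v_1'$ and $v_i'$. So $T^{-k_1}\gamma$ lies in a finite set, and (ii) follows.

Finally, a subgroup of $\overline{\widehat\Gamma}$ properly containing $\widehat\Gamma$ has finite index by (i). It therefore equals $\overline{\widehat\Gamma}$.
\end{proof}

\begin{corollary}\label{cor:VHS}
Let $\Gamma_0$ be as in Theorem~\ref{thm:D}. Then there is a largest thin group $\widehat\Gamma$ containing $\Gamma_0$. It contains $\Gamma_0$ with finite index and is maximal in a congruence subgroup. This applies to the seven thin hypergeometric Calabi--Yau families.
\end{corollary}

\begin{proof}
Pass to a finite cover of the base orbifold that is a surface. Its monodromy group $\Pi$ has finite index in $\Gamma_0$ and contains a transvection. Filip \cite[Theorem~2]{Fil} proves the second inequality of \eqref{eq:gap} and the existence of $\xi$ under Assumption~A. The first inequality is the Lipschitz bound for the logarithm of the Hodge norm, see \cite[Proposition~2.1]{YZ}. So Theorem~\ref{thm:max} applies to $\Pi$. The group $\Gamma_0$ is thin because $\Pi$ is, and hence lies in $\widehat\Gamma$.
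\end{proof}

\subsection{The mirror quintic}

Let $\Gamma_0=\langle A,B\rangle$ be the hypergeometric group of $f=(x-1)^4$ and $g=x^4+x^3+x^2+x+1$, and let $V_\Z$ be any invariant lattice. Brav and Thomas \cite{BT} proved that $\Gamma_0\cong\Z*\Z/5$.

\begin{corollary}\label{cor:quintic}
Every subgroup of $\Sp(V_\Z)$ properly containing $\{\pm1\}\Gamma_0$ has finite index. The group $\Gamma_0$ is a maximal subgroup of the congruence subgroup $\overline{\Gamma_0}$.
\end{corollary}

\begin{proof}
The base orbifold has two cusps, with monodromies $T$ and $A$. So the rational points of $\Lambda$ form the two orbits $\Gamma_0[w]$ and $\Gamma_0[e]$, where $e$ spans $\ker(A-1)$. By Theorem~\ref{thm:max}(ii), the stabilizers of $[w]$ and $[e]$ in $\widehat\Gamma$ contain $\langle T\rangle$ and $\langle A\rangle$ with finite index. Powers of $T$ and of $A$ have different Jordan types, so $\widehat\Gamma$ preserves each of the two orbits.

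In particular, $\widehat\Gamma$ preserves the lattice $M$ spanned by $\Gamma_0w$. By \eqref{eq:series}, $\Z[A]w$ is $T$-invariant. Hence $M=\Z[A]w\cong\Z[x]/(x-1)^4$.

Let $\gamma\in\widehat\Gamma$ fix $[e]$, and put $Y=\log A$. Since $\gamma$ normalizes a finite-index subgroup of $\langle A\rangle$, we have $\gamma Y\gamma^{-1}=\pm Y$. The quadratic form $\omega(x,Y^3x)$ is nonzero and semidefinite, so the sign is $+$. Thus $\gamma$ is a polynomial in the regular nilpotent element $Y$, and $\pm\gamma$ is unipotent. Some power of $\gamma$ lies in $\langle A\rangle$, so
\[\pm\gamma=\exp(\tau Y)=1+\tau(A-1)+\cdots,\qquad\tau\in\mathbb Q.\]
This preserves $M$ only if $\tau\in\Z$. As $\widehat\Gamma[e]=\Gamma_0[e]$, we conclude that $\widehat\Gamma=\{\pm1\}\Gamma_0$.

Since $f\equiv g\pmod5$, formula \eqref{eq:series} shows that $T$ acts trivially on $M/5M$. So $\Gamma_0$ acts on $M/5M$ through the unipotent group generated by $A$, and $-1\notin\overline{\Gamma_0}$. A subgroup of $\overline{\Gamma_0}$ properly containing $\Gamma_0$ is therefore not contained in $\widehat\Gamma$. It has finite index, and hence equals $\overline{\Gamma_0}$.
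\end{proof}

\end{document}
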